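\documentclass{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\om}{\varpi}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[Fusion products and the Feigin--Loktev conjecture]
{Fusion Products for Current Algebras and the Feigin--Loktev Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
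The fusion product of Feigin and Loktev is a graded version of a tensor product
of irreducible modules over a simple Lie algebra. Its definition involves
distinct complex parameters, and it was conjectured not to depend on them. We
disprove this conjecture for every simple Lie algebra of rank at least three.
The module varies in continuous families, and even its graded character depends
on the parameters. In type $A$ the graded character can impose any algebraic
relation on their cross-ratios. In type $E_6$ the module already varies with
three factors, and the fusion product is not associative.
\end{abstract}

\maketitle

\section{Introduction}

Solvable lattice models lead to $q$-analogues of the tensor product
multiplicities of a complex simple Lie algebra $\g$. When the tensor factors are
Kirillov--Reshetikhin (KR) modules, the exponent of $q$ is the energy function
of an affine crystal, and Hatayama et al.~\cite{HKOTT} conjectured that the
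resulting sums $X$ are given by fermionic formulas $M$. Schilling and
Sternberg~\cite{SS} built a model for the KR crystal $B^{2,s}$ of type
$D_n^{(1)}$ and characterized it by its classical decomposition, perfectness and
energy. They pointed to the existence of the crystals and to the identity $X=M$
as the problems ahead. Both have since been settled for all nonexceptional
types~\cite{OS,N1,OSS}.

These crystals grade only special tensor products. In type $A$, for instance,
the highest weights must be rectangles. The construction meant to grade
\emph{all} tensor products is the fusion product of Feigin and
Loktev~\cite{FL}. Let $\la=(\la_1,\ldots,\la_n)$ be dominant weights, and let
$z=(z_1,\ldots,z_n)$ be a \emph{configuration}, that is, a tuple of distinct
complex numbers. The current algebra $\g[t]$ acts on
$V(\la_1)\otimes\cdots\otimes V(\la_n)$ by evaluation at the points $z_i$. The
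product of the highest weight vectors generates this module, so the degree in
$t$ filters it. The associated graded module is the fusion product
\[
F_z(\la)=V(\la_1)*\cdots*V(\la_n).
\]
For KR modules the same construction has graded multiplicities
$M$~\cite{AK,DK}. It therefore extends the energy grading to arbitrary highest
weights, provided that the auxiliary points play no role.

\begin{Conj}[\cite{FL}]\label{conj}
Let $\la_1,\ldots,\la_n$ be dominant weights.
\begin{enumerate}
\item Up to isomorphism, $F_z(\la)$ does not depend on $z$. In particular, its
graded character $\ch F_z(\la)$ does not depend on $z$.
\item The fusion product is associative: $F_z(\la)$ can be computed by fusing
two modules at a time, in any order.
\end{enumerate}
\end{Conj}

Independence of the parameters is known for $\mathfrak{sl}_2$~\cite{FL,FF,CV},
for fusion products that are Weyl or Demazure modules~\cite{CL,FoL,CV}, and for
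KR modules of all types~\cite{AK,DK,N2}. Approaches to the general case through
Gr\"obner bases and through arc schemes are developed in~\cite{FFG,DF}. We know
of no earlier counterexample.

Two configurations are \emph{affinely equivalent} if they differ by a map
$t\mapsto at+b$. Such configurations give isomorphic fusion products for trivial
reasons. Two or more disjoint pairs $\{a_i,b_i\}$ are \emph{in involution} if
the quadratics $(t-a_i)(t-b_i)$ span a space of dimension two. Equivalently,
some involution in $PGL_2(\C)$ interchanges $a_i$ and $b_i$ for all $i$. For
example, pairs of the form $\{a,-a\}$ are in involution, while three or more
generic pairs are not. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\g$ be a simple Lie algebra of rank at least three.
\begin{enumerate}
\item There is a tuple $\la$ such that the isomorphism class of $F_z(\la)$
determines $(z_1,z_2,z_3,z_4)$ up to affine equivalence.
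\item There is a tuple $\la$ such that $\ch F_z(\la)$ determines whether the
pairs $\{z_1,z_2\}$, $\{z_3,z_4\}$, $\{z_5,z_6\}$, $\{z_7,z_8\}$ are in
involution.
\end{enumerate}
\end{theorem}

Any two configurations of two points are affinely equivalent, so a product
computed two modules at a time has no parameters. Hence both parts of
Conjecture~\ref{conj} fail in every rank at least three. By part~1 of the
theorem, restricting to generic $z$ does not restore independence of the module.
The rank two case is not decided here.

The tuples in Theorem~\ref{thm:main} are explicit but long. In types $D$ and $E$
there are short ones. Nodes are numbered as in Bourbaki, so that in both $D_4$
and $E_6$ the adjoint representation is $V(\om_2)$.

\begin{theorem}\label{thm:small}
\mbox{}
\begin{enumerate}
\item In type $D_4$, let
$\la=(\om_2,\ \om_3+\om_4,\ \om_1+\om_4,\ \om_1+\om_3)$. Then
$F_z(\la)\cong F_{z'}(\la)$ if and only if $z$ and $z'$ are affinely equivalent.
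\item In type $D_4$, let $\la$ consist of three copies of $\om_2$ and two copies
each of $\om_3+\om_4$, $\om_1+\om_4$ and $\om_1+\om_3$. Then $\ch F_z(\la)$
determines whether the three pairs of points carrying the latter weights are in
involution.
\item In type $E_6$, let $\la=(\om_2,\ 2\om_5+\om_6,\ \om_1+2\om_3)$. Then
$F_z(\la)\cong F_{z'}(\la)$ if and only if $z$ and $z'$ are affinely equivalent.
Moreover,
\[
\bigl(V(\la_1)*V(\la_2)\bigr)*V(\la_3)\not\cong
V(\la_1)*\bigl(V(\la_2)*V(\la_3)\bigr).
\]
\end{enumerate}
\end{theorem}

Three is the smallest possible number of factors. Finally, the exceptional
configurations can be arbitrarily complicated. For a configuration $z$, let
$a_k(z)$ be the image of $z_{k+3}$ under the M\"obius map sending $z_1,z_2,z_3$
to $0,1,\infty$.

\begin{theorem}\label{thm:univ}
Let $h\in\mathbb{Z}[x_1,\ldots,x_r]$, and let $a_1,\ldots,a_r$ be distinct
elements of $\C\setminus\{0,1\}$ with $h(a_1,\ldots,a_r)=0$. Then for some $N$
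there are a tuple $\la$ of dominant weights of $\mathfrak{sl}_N$ and a
configuration $z$ with $a_k(z)=a_k$ for $1\le k\le r$, such that
\[
\ch F_{z'}(\la)=\ch F_z(\la)\quad\Longrightarrow\quad
h\bigl(a_1(z'),\ldots,a_r(z')\bigr)=0 .
\]
\end{theorem}

In particular, for every algebraic number $a\ne0,1$ there is a graded character
of a fusion product which occurs only when a certain cross-ratio is a Galois
conjugate of $a$.

The proofs rest on one observation. Suppose that every coordinate of a highest
weight is either zero or large. Then the corresponding factor can be removed
from the fusion product, at the cost of changing the filtration on the other
factors. Fourier~\cite{F} showed that fusion with a single large regular weight
recovers the PBW filtration studied in~\cite{FFL}. With several singular weights
we obtain weighted PBW filtrations, of the kind considered in~\cite{FFFM},
together with a rescaling of the root vectors that depends on $z$. We also use
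the graded coordinate rings of finite point sets. These go back to Garsia and
Procesi~\cite{GP} and were related to fusion products by Kedem~\cite{K}. The
proof of Theorem~\ref{thm:univ} encodes arithmetic by incidences, following von
Staudt and Mn\"ev~\cite{M}.

Section~\ref{sec:review} fixes notation and recalls the fusion product. In
section~\ref{sec:remove} we show how to remove large factors.
Theorem~\ref{thm:small} is proved in section~\ref{sec:small},
Theorem~\ref{thm:main} in section~\ref{sec:three}, and Theorem~\ref{thm:univ} in
section~\ref{sec:univ}. Section~\ref{sec:disc} lists what remains open. Two
lemmas of elementary geometry are proved in the appendices.

\section{Review of fusion products}\label{sec:review}

\subsection{Notation}
Let $\alpha_i$ and $\om_i$, for $i\in I$, be the simple roots and fundamental
weights of $\g$. Write $\Phi$ for the set of \emph{positive} roots and $h_\beta$
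for the coroot of $\beta$. Let $\n$ be the span of the negative root vectors
$f_\beta$, $\beta\in\Phi$. For $K\subset I$, let $\Phi_K$ be the set of positive
roots supported on $K$, and let $\n_K\subset\n$ be the corresponding subalgebra.
Denote by $V_K(\la)$ the irreducible module of highest weight $\la$ over the
Levi subalgebra of $K$. Recall that
\begin{equation}\label{eq:pres}
V(\la)\cong U(\n)\Big/\sum_{i\in I}U(\n)f_{\alpha_i}^{\la(h_{\alpha_i})+1}.
\end{equation}
We write $[P]=1$ if a statement $P$ is true, and $[P]=0$ otherwise.

All our modules have a distinguished generator $v$. We grade them by
\emph{depth}: $v$ has depth $0$, and $f_\beta\otimes t^k$ raises the depth by
$\beta$. The component of depth $\gamma$ of $W$ is $W_\gamma$. If $W$ is also
graded by degree, then
\[
\ch W=\sum_{\gamma,k}\dim W_{\gamma,k}\,q^ke^{-\gamma}.
\]
Two $\n[t]$-modules \emph{agree up to depth $\gamma$} if they become isomorphic,
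preserving generators and gradings, after factoring out the components whose
depth is not $\le\gamma$.

\subsection{Fusion products}
Let $X_1,\ldots,X_n$ be finite-dimensional graded $\g[t]$-modules. Assume that
$X_i$ is generated by a weight vector $v_i$ of degree zero which is killed by
the positive root currents and by $t\h[t]$. The basic example is $V(\la_i)$,
with $t\g[t]$ acting by zero. Let $X_i(z_i)$ be the pullback of $X_i$ under
$t\mapsto t+z_i$.

For a configuration $z$, the module $X_1(z_1)\otimes\cdots\otimes X_n(z_n)$ is
generated by $v=v_1\otimes\cdots\otimes v_n$~\cite{FL}. It is filtered by the
subspaces
\[
U(\g[t])_{\le k}\,v=U(\n[t])_{\le k}\,v,
\]
where the subscript refers to the degree in $t$. The associated graded module is
the fusion product $X_1*\cdots*X_n$. It is again a module of the kind just
described. Agreement up to depth $\gamma$ is preserved by tensor products and by
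fusion products.

\begin{Lemma}\label{lem:basic}
\mbox{}
\begin{enumerate}
\item Affinely equivalent configurations give isomorphic fusion products.
\item If two fusion products are isomorphic as $\g[t]$-modules, then their
generators have the same annihilator in $U(\n[t])$.
\item For $K\subset I$, the sum of the components of $F_z(\la)$ whose depth is
supported on $K$ is the fusion product of the modules $V_K(\la_i)$.
One-dimensional factors may be omitted from this product.
\end{enumerate}
\end{Lemma}

\begin{proof}
An affine substitution in $t$ preserves the filtration, and it acts on the
associated graded algebra by rescaling $t$. A graded module is isomorphic to its
pullback under a rescaling. This gives (1). An isomorphism preserves the highest
weight line, which gives (2). Part (3) holds because $U(\n[t])$ and $U(\n_K[t])$
have the same components of depth supported on $K$.
\end{proof}

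By part~3, a counterexample for a subdiagram is a counterexample for $\g$.

\section{Removing large tensor factors}\label{sec:remove}

We consider subalgebras of $\n[t]$ of the form
\begin{equation}\label{eq:s}
\s=\bigoplus_{\beta\in\Phi}f_\beta\otimes c_\beta(t)\C[t],
\end{equation}
where the $c_\beta$ are monic polynomials. Put $w(\beta)=\deg c_\beta$. The
leading terms of the elements of $\s$ span the graded subalgebra
\[
\s_0=\bigoplus_{\beta\in\Phi}f_\beta\otimes t^{w(\beta)}\C[t].
\]
If $W=U(\s)v$ is a cyclic $\s$-module, set
$G_kW=(U(\s)\cap U(\n[t])_{\le k})\,v$. By the PBW theorem, $G_kW$ is spanned by
the vectors
\begin{equation}\label{eq:span}
(f_{\beta_1}\otimes c_{\beta_1}t^{j_1})\cdots
(f_{\beta_p}\otimes c_{\beta_p}t^{j_p})\,v,
\qquad \sum_i\bigl(w(\beta_i)+j_i\bigr)\le k,
\end{equation}
and the factors may be taken in any fixed order. The associated graded space
$\gr W$ is a cyclic $\s_0$-module. We write
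$\Ind_\s W=U(\n[t])\otimes_{U(\s)}W$.

\begin{Lemma}\label{lem:ind}
\mbox{}
\begin{enumerate}
\item Filter $\Ind_\s W$ by the subspaces $U(\n[t])_{\le k}(1\otimes v)$. The
associated graded module is $\Ind_{\s_0}\gr W$.
\item Let $\s'$ be a second subalgebra of the form \eqref{eq:s}, with $c'_\beta$
prime to $c_\beta$ for all $\beta$. Then
$\Ind_\s W\otimes\Ind_{\s'}\C\cong\Ind_{\s\cap\s'}W$, and the isomorphism
preserves generators.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal{B}$ be the set of ordered monomials in the elements
$f_\beta\otimes t^j$ with $j<w(\beta)$. These elements and the
$f_\beta\otimes c_\beta t^j$ together form a basis of $\n[t]$ compatible with
the filtration by degree. By the PBW theorem, the $k$-th step of the filtration
of $\Ind_\s W$ is therefore
$\bigoplus_{b\in\mathcal{B}}b\otimes G_{k-\deg b}W$. Hence the natural map
$\Ind_{\s_0}\gr W\to\gr\Ind_\s W$ is bijective.

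In (2) we have $\s+\s'=\n[t]$. So the restriction of $\Ind_{\s'}\C$ to $\s$ is
$U(\s)\otimes_{U(\s\cap\s')}\C$. Now apply the tensor identity
$\Ind(A)\otimes B\cong\Ind(A\otimes B)$, first for $\s\subset\n[t]$ and then for
$\s\cap\s'\subset\s$.
\end{proof}

\begin{Def}
Let $\gamma=\sum_i\gamma_i\alpha_i$ and $J\subset I$. A dominant weight $\mu$ is
\emph{$\gamma$-large of type $J$} if $\mu(h_{\alpha_i})=0$ for $i\in J$ and
$\mu(h_{\alpha_i})\ge\gamma_i$ for $i\notin J$.
\end{Def}

Let $W=V(\la_1)(z_1)\otimes\cdots\otimes V(\la_n)(z_n)$. We call $W$ the
\emph{core}. Adjoin further factors $V(\mu_j)(x_j)$ for $1\le j\le m$, where
$\mu_j$ is $\gamma$-large of type $J_j$ and all $n+m$ points are distinct.
Define $\s$ by
\begin{equation}\label{eq:c}
c_\beta(t)=\prod_{j:\ \beta\notin\Phi_{J_j}}(t-x_j).
\end{equation}
Thus $\s$ consists of the $a\in\n[t]$ with $a(x_j)\in\n_{J_j}$ for all $j$.
Since $c_\beta(z_i)\ne0$, evaluation at $z_1,\ldots,z_n$ maps $\s$ onto
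$\n^{\oplus n}$. Hence $W$ is a cyclic $\s$-module.

\begin{Prop}\label{prop:remove}
The fusion product $F$ of all $n+m$ factors agrees up to depth $\gamma$ with
$\Ind_{\s_0}\gr W$. Consequently:
\begin{enumerate}
\item $\ch F$ determines $\dim(\gr W)_{\gamma,k}$ for all $k$;
\item an element of $U(\s_0)$ of depth $\gamma$ kills the generator of $F$ if
and only if it kills the generator of $\gr W$.
\end{enumerate}
\end{Prop}

\begin{proof}
By \eqref{eq:pres}, $V(\mu_j)$ agrees up to depth $\gamma$ with
$U(\n)/U(\n)\n_{J_j}$. So $V(\mu_j)(x_j)$ agrees up to depth $\gamma$ with
$\Ind_{\s_j}\C$, where $\s_j=\{a\mid a(x_j)\in\n_{J_j}\}$. Applying
Lemma~\ref{lem:ind}(2) $m$ times, the whole tensor product agrees with
$\Ind_\s W$. The first statement now follows from Lemma~\ref{lem:ind}(1).

It follows that, up to depth $\gamma$,
\[
\ch F=\ch(\gr W)\prod_{\beta\in\Phi}\ \prod_{0\le j<w(\beta)}
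(1-q^je^{-\beta})^{-1}.
\]
The product is invertible and does not involve the points, which proves (1).
Part (2) holds because $\gr W$ embeds in $\Ind_{\s_0}\gr W$.
\end{proof}

\section{Small counterexamples}\label{sec:small}

In this section $\g$ is of type $D_4$ or $E_6$, and $\gamma=\theta=\om_2$ is the
highest root. We identify roots with coroots, so that $V(\theta)=\g$,
$v=e_\theta$ and $V(\theta)_\theta=\h$. In a Chevalley basis, $f_\theta v$ is
$\pm\theta$.

The coefficient of $\alpha_2$ in a root $\beta$ is $(\beta,\theta)$. If it is
$0$, then $f_\beta v=0$. If it is $1$, then $\theta-\beta$ is a root with the
same property, and there is a sign $\epsilon_\beta$ with
\[
\epsilon_\beta f_\beta f_{\theta-\beta}\,v=\beta\in\h .
\]
We call $\{\beta,\theta-\beta\}$ a \emph{pair}. Its \emph{cost} is
$w(\beta)+w(\theta-\beta)$, which is at least $w(\theta)$. Put
\[
u_\beta=\epsilon_\beta\,(f_\beta\otimes t^{w(\beta)})
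(f_{\theta-\beta}\otimes t^{w(\theta-\beta)})\in U(\s_0).
\]

Suppose that the core is a product of copies of $V(\theta)$, and place the roots
orthogonal to $\theta$ on the right in \eqref{eq:span}. Then in depth $\theta$
only $f_\theta$ and the pairs contribute. In particular, for the core
$V(\theta)(z_1)$ we have the following.
\begin{itemize}
\item For $k\ge w(\theta)$, the space $G_k\h$ is spanned by $\theta$ and the
members of the pairs of cost at most $k$.
\item In $\gr W$, the vector $u_\beta v$ is the class of
$c_\beta(z_1)c_{\theta-\beta}(z_1)\,\beta$, in degree equal to the cost of the
pair.
\end{itemize}

\subsection{Type $D_4$ with four factors}
Here $\theta=\alpha_1+2\alpha_2+\alpha_3+\alpha_4$. In this subsection and the
next, $j$ runs over $\{1,3,4\}$. The four pairs are represented by $\alpha_2$
and by $b_j=\alpha_2+\alpha_j$. The only linear relation among these roots and
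$\theta$ is
\begin{equation}\label{eq:D4}
b_1+b_3+b_4=\theta+\alpha_2 .
\end{equation}
The weight $\nu_j=\om_1+\om_3+\om_4-\om_j$ is $\theta$-large of type $\{2,j\}$.
Place copies of $V(\nu_j)$ at the roots of a monic polynomial $p_j$, and put
$\Pi=p_1p_3p_4$. Then \eqref{eq:c} gives
\[
c_{\alpha_2}=1,\qquad c_{b_j}=\Pi/p_j,\qquad
c_{\theta-\alpha_2}=c_{\theta-b_j}=c_\theta=\Pi .
\]

Take $p_j=t-x_j$ and the core $V(\theta)(z_1)$. The pair of $\alpha_2$ has cost
$3$, and the other three pairs have cost $5$. So $G_4\h$ is spanned by $\theta$
and $\alpha_2$. The vector $u_{b_j}v$ is the class of
$\Pi(z_1)^2b_j/(z_1-x_j)$ in the plane $\h/G_4\h$. By \eqref{eq:D4} and
Proposition~\ref{prop:remove}(2), the three vectors $u_{b_j}v$ of the fusion
product satisfy, up to a scalar, exactly one linear relation:
\[
(z_1-x_1)\,u_{b_1}v+(z_1-x_3)\,u_{b_3}v+(z_1-x_4)\,u_{b_4}v=0 .
\]
By Lemma~\ref{lem:basic}(2), the fusion product determines the point
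$(z_1-x_1:z_1-x_3:z_1-x_4)$ of $\mathbb{P}^2$. This point determines the
configuration up to affine equivalence. Together with Lemma~\ref{lem:basic}(1),
this proves Theorem~\ref{thm:small}(1).

\subsection{Type $D_4$ with nine factors}
Now let each $p_j$ be quadratic. Let the core be three copies of $V(\theta)$,
placed at the set $Z$ of roots of a monic cubic $P$. Write $f^{(y)}$ for $f$
acting on the factor at $y\in Z$. The space $W_\theta$ is spanned by the vectors
\[
f_\theta^{(y)}v,\qquad
e_\beta(y,y')=\epsilon_\beta f_\beta^{(y)}f_{\theta-\beta}^{(y')}v
\qquad(y,y'\in Z,\ \beta\in\{\alpha_2,b_1,b_3,b_4\}).
\]
The only relations are the three copies of \eqref{eq:D4}, which involve the
vectors with $y=y'$.

We have $w(\theta)=6$. The pair of $\alpha_2$ has cost $6$, and the other pairs
have cost $10$. Every function on $Z$ is a polynomial of degree at most $2$.
Hence, for $k\ge10$, the space $G_kW_\theta$ is spanned by all
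$f_\theta^{(y)}v$, all $e_{\alpha_2}(y,y')$, and the vectors
\[
\sum_{y,y'\in Z}c_{b_j}(y)\,\Pi(y')\,g(y,y')\,e_{b_j}(y,y'),
\]
where $g$ is a polynomial of degree at most $k-10$. In particular
$G_{14}W_\theta=W_\theta$.

The polynomials of degree at most $3$ form a hyperplane in the space of
functions on $Z\times Z$. By Lagrange interpolation it is the kernel of
$g\mapsto\sum g(y,y')/(P'(y)P'(y'))$. So a linear form on $W_\theta$ that
vanishes on $G_{13}W_\theta$ is given by
\[
e_{b_j}(y,y')\longmapsto\frac{a_j\,p_j(y)}{\Pi(y)\Pi(y')P'(y)P'(y')}
\]
for some scalars $a_j$, and is zero on the other spanning vectors. Such an
assignment respects \eqref{eq:D4} if and only if $\sum_ja_jp_j$ vanishes on $Z$.
Since $|Z|=3$, this means $\sum_ja_jp_j=0$. Therefore
\[
\dim(\gr W)_{\theta,14}=3-\dim\operatorname{span}(p_1,p_3,p_4).
\]
By Proposition~\ref{prop:remove}(1), this proves Theorem~\ref{thm:small}(2).

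\begin{Example}
Place the three adjoint representations at $5,6,7$. Place the two copies of
$V(\nu_1)$ at $\pm1$ and those of $V(\nu_3)$ at $\pm2$. The graded character
changes when the two copies of $V(\nu_4)$ are moved from $\{3,-3\}$ to
$\{3,4\}$.
\end{Example}

\subsection{Type $E_6$ with three factors}
Here $\theta=\alpha_1+2\alpha_2+2\alpha_3+3\alpha_4+2\alpha_5+\alpha_6$. The
weights $\la_2=2\om_5+\om_6$ and $\la_3=\om_1+2\om_3$ are $\theta$-large of
types $J=\{1,2,3,4\}$ and $J'=\{2,4,5,6\}$. The core is $V(\theta)(z_1)$, and
\[
c_\beta=(t-z_2)^{[\beta\notin\Phi_J]}(t-z_3)^{[\beta\notin\Phi_{J'}]}.
\]
The roots in $\Phi_J\cup\Phi_{J'}$ that involve $\alpha_2$ are $\alpha_2$ and
$\alpha_2+\alpha_4$, which lie in both sets, and
\begin{align*}
b_1&=\alpha_2+\alpha_4+\alpha_3,& b_2&=b_1+\alpha_1&&\text{in }\Phi_J,\\
b_3&=\alpha_2+\alpha_4+\alpha_5,& b_4&=b_3+\alpha_6&&\text{in }\Phi_{J'}.
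\end{align*}
If $\beta$ is one of these six roots, then $\theta-\beta$ lies in neither set.
So the first two pairs have cost $2$, the pairs of the $b_i$ have cost $3$, and
all others have cost $4$. Thus $G_2\h$ is spanned by $\theta,\alpha_2,\alpha_4$.
The $b_i$ span the three-dimensional space $\h/G_2\h$, and their only relation
there comes from
\[
b_1+b_2+b_3+b_4=\theta+2\alpha_2+\alpha_4 .
\]
As before, the four vectors $u_{b_i}v$ of the fusion product satisfy exactly one
linear relation:
\begin{equation}\label{eq:E6}
(z_1-z_2)(u_{b_1}+u_{b_2})\,v+(z_1-z_3)(u_{b_3}+u_{b_4})\,v=0 .
\end{equation}
So the fusion product determines $(z_1-z_2:z_1-z_3)$. This proves the first
statement of Theorem~\ref{thm:small}(3).

We turn to the two bracketings, and work up to depth $\theta$. By
Proposition~\ref{prop:remove} with trivial core, $V(\la_2)*V(\la_3)$ agrees with
$\Ind_{\s_0}\C$. Placed at $z_2$, this module is $\Ind_\s\C$ with
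$c_\beta=(t-z_2)^{w(\beta)}$. By Lemma~\ref{lem:ind}, the calculation above
applies to $V(\la_1)*(V(\la_2)*V(\la_3))$ with $z_3=z_2$. The only relation is
\eqref{eq:E6} with equal coefficients. In particular
$(u_{b_3}+u_{b_4})v\ne0$ in this module.

On the other hand, $V(\la_1)*V(\la_2)$ agrees with $\Ind_{\mathfrak r}V'$. Here
$\mathfrak r$ is given by the polynomials $t^{[\beta\notin\Phi_J]}$, and $V'$ is
the graded module of $V(\theta)$ for the filtration defined by $J$ alone. On
$V'$, the element $f_\beta\otimes t^k$ acts by zero when
$k>[\beta\notin\Phi_J]$. Step $1$ of that filtration of $\h$ is spanned by
$\theta,\alpha_1,\ldots,\alpha_4$, so it contains $b_3+b_4$. Hence
\[
\sum_{i=3,4}\epsilon_{b_i}(f_{b_i}\otimes t)(f_{\theta-b_i}\otimes t)\,v=0
\quad\text{in }V'.
\]
Place $V(\la_1)*V(\la_2)$ at $0$ and $V(\la_3)$ at $-1$. By
Lemma~\ref{lem:ind}(2), the generator of the tensor product is killed by
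\[
\sum_{i=3,4}\epsilon_{b_i}(f_{b_i}\otimes t)
\bigl(f_{\theta-b_i}\otimes t(t+1)\bigr).
\]
The leading term of this element is $u_{b_3}+u_{b_4}$. So
$(u_{b_3}+u_{b_4})v=0$ in $(V(\la_1)*V(\la_2))*V(\la_3)$. By
Lemma~\ref{lem:basic}(2), the two bracketings are not isomorphic. This completes
the proof of Theorem~\ref{thm:small}.

\section{Counterexamples in rank three}\label{sec:three}

\subsection{Overview}
Every connected Dynkin diagram of rank at least three contains $A_3$, $B_3$ or
$C_3$. By Lemma~\ref{lem:basic}(3), it suffices to prove Theorem~\ref{thm:main}
for these three types, which we treat together. We choose four roots and four
modules, arranged in a cycle, so that each module kills the product of two
neighboring root vectors. Large factors then isolate a piece of the fusion
product which is the graded coordinate ring of a finite subset of $\C^4$. We
compute the relevant part of this ring by duality.

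\subsection{The roots and weights}
The index $e$ runs over $\{1,2,3,4\}$ and is read modulo $4$. In the usual
coordinates, define roots $\beta_e$ and their sum $\gamma$ as follows.
\[
\begin{array}{c|cccc|c}
&\beta_1&\beta_2&\beta_3&\beta_4&\gamma\\ \hline
A_3&\ve_2-\ve_3&\ve_1-\ve_3&\ve_1-\ve_4&\ve_2-\ve_4&
2\alpha_1+4\alpha_2+2\alpha_3\\
B_3&\ve_2-\ve_3&\ve_1-\ve_3&\ve_1+\ve_2&\ve_2&
2\alpha_1+5\alpha_2+3\alpha_3\\
C_3&\ve_2-\ve_3&\ve_1-\ve_3&\ve_1+\ve_2&2\ve_2&
2\alpha_1+6\alpha_2+2\alpha_3
\end{array}
\]
In each case the supports of $\beta_1,\beta_2,\beta_3,\beta_4$ are $\{2\}$,
$\{1,2\}$, $\{1,2,3\}$, $\{2,3\}$. Put
\[
\kappa_1=\om_2+6\om_3,\quad \kappa_2=\om_1,\quad \kappa_3=\om_3,\quad
\kappa_4=6\om_1+\om_2,\quad \kappa_0=6(\om_1+\om_2+\om_3).
\]
Let $J_0=\emptyset$, $J_1=\{2\}$, $J_2=\{1,2\}$, $J_3=\{2,3\}$, and define
\[
\mu_s=6\sum_{i\notin J_s}\om_i,\qquad
\ell(\beta)=\sum_{s=0}^3 11^s\,[\beta\notin\Phi_{J_s}],\qquad
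L=\sum_e\ell(\beta_e).
\]
The weight $\mu_s$ is $\gamma$-large of type $J_s$. Whenever $\beta$, $\beta'$
and $\beta+\beta'$ are positive roots, we have
\begin{equation}\label{eq:subadd}
\ell(\beta+\beta')<\ell(\beta)+\ell(\beta').
\end{equation}
Indeed, each summand of $\ell$ is subadditive, and the one with $s=0$ is
strictly so.

\begin{Lemma}\label{lem:roots}
\mbox{}
\begin{enumerate}
\item $V(\kappa_e)$ has no vector of depth $\beta_e+\beta_{e+1}$.
\item The only multiset of positive roots with sum $\gamma$ on which $\ell$ sums
to $L$ is $\{\beta_1,\beta_2,\beta_3,\beta_4\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $e=1$ the depth is $\alpha_1+2\alpha_2$, whereas the nonzero depths of
$V_{\{1,2\}}(\kappa_1)$ are $\alpha_2$ and $\alpha_1+\alpha_2$.

For $e=4$ the depth is $2\alpha_2+\alpha_3$ in types $A_3$ and $B_3$, and
$3\alpha_2+\alpha_3$ in type $C_3$. The nonzero depths of
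$V_{\{2,3\}}(\kappa_4)$ are $\alpha_2$ and $\alpha_2+\alpha_3$, together with
$\alpha_2+2\alpha_3$ and $2\alpha_2+2\alpha_3$ in type $B_3$, and
$2\alpha_2+\alpha_3$ in type $C_3$.

For $e=2$ the module is the natural representation. The weight
$\kappa_2-\beta_2-\beta_3$ is $-\ve_1+\ve_3+\ve_4$ or $-\ve_1-\ve_2+\ve_3$, and
does not occur in it.

For $e=3$, type $A_3$ is symmetric to the case $e=2$. In types $B_3$ and $C_3$,
the $\ve_2$-coordinate of $\kappa_3-\beta_3-\beta_4$ is $-3/2$ and $-2$
respectively. The weights of $V(\om_3)$ have coordinates of absolute value at
most $1/2$ and $1$ respectively. This proves (1).

A multiset as in (2) has at most $10$ elements, since $\gamma$ has height at
most $10$. Writing $L$ in base $11$ shows that it has $4,3,2,2$ elements outside
$\Phi_{J_0},\Phi_{J_1},\Phi_{J_2},\Phi_{J_3}$ respectively. So it consists of
$\alpha_2$, one further root in $\Phi_{J_2}$, one further root in $\Phi_{J_3}$,
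and one root of full support. The coefficient of $\alpha_2$ in $\gamma$ is the
largest that such a quadruple can have. This determines all four roots, except
for the third in type $B_3$ and the fourth in type $C_3$. The remaining root is
determined by the sum.
\end{proof}

Fix $d\in\{1,2\}$. The core $W$ consists of $d$ copies of $V(\kappa_e)$ for each
$e$, in this order, followed by two copies of $V(\kappa_0)$. It has $n=4d+2$
factors $V(\la_i)(z_i)$. We adjoin $100\cdot11^s$ copies of $V(\mu_s)$ for
$0\le s\le3$, so that $w(\beta)=100\,\ell(\beta)$. This defines the tuple $\la$
of Theorem~\ref{thm:main}, with $d=1$ for part~1 and $d=2$ for part~2.

\subsection{Reduction to a finite set of points}
Let $p_e$ be the monic polynomial of degree $d$ whose roots are the points
carrying $\kappa_e$. Put
\[
Z_e=\{z_i\mid 1\le i\le n,\ \la_i(h_{\beta_e})>0\}.
\]
Each $Z_e$ contains the points carrying $\kappa_0$, $\kappa_1$ and $\kappa_4$,
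so $2d+2\le|Z_e|\le10$. The roots of $p_e$ lie in $Z_e\cap Z_{e+1}$. Define
\[
X=\{y\in Z_1\times Z_2\times Z_3\times Z_4\mid
\text{for no $e$ is $y_e=y_{e+1}$ a root of $p_e$}\}.
\]
Filter the ring $\C[X]$ of functions on $X$ by the total degree of polynomials
in $y_1,\ldots,y_4$. Let $R(X)$ be the associated graded ring. It vanishes in
degrees above $T=\sum_e(|Z_e|-1)$, and $T\le36$.

\begin{Prop}\label{prop:points}
For $0\le k<100$ there is an isomorphism
$R(X)_k\cong(\gr W)_{\gamma,\,100L+k}$ given by
\[
\prod_e y_e^{a_e}\longmapsto
\prod_e\bigl(f_{\beta_e}\otimes t^{w(\beta_e)+a_e}\bigr)\,v .
\]
\end{Prop}

\begin{proof}
Filter $U(\n)$ by giving $f_\beta$ the degree $\ell(\beta)$. By
\eqref{eq:subadd}, the associated graded algebra is $S(\n)$. Each $V(\la_i)$
inherits a filtration, with associated graded module $\gr_\ell V(\la_i)$. Let
$W^{\le r}$ be the tensor product filtration of $W$, so that
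$\gr_\ell W=\bigotimes_i\gr_\ell V(\la_i)$.

We first describe $W^{\le L}_\gamma/W^{\le L-1}_\gamma$. By
Lemma~\ref{lem:roots}(2), it is spanned by the classes
\[
b(y)=\prod_e f_{\beta_e}^{(y_e)}\,v,\qquad y\in\{z_1,\ldots,z_n\}^4,
\]
where the superscript indicates the tensor factor acted upon. The same lemma
shows that a subset of $\{\beta_1,\ldots,\beta_4\}$ is determined by its sum and
its $\ell$-degree. So distinct $b(y)$ lie in distinct multigraded components of
$\bigotimes_i\gr_\ell V(\la_i)$, and the nonzero ones form a basis.

We claim that $b(y)\ne0$ exactly when $y\in X$. By \eqref{eq:subadd}, every
monomial of depth $\beta$ other than $f_\beta$ has $\ell$-degree greater than
$\ell(\beta)$. Hence $f_\beta v\neq0$ in $\gr_\ell V(\kappa)$ if and only if
$\kappa(h_\beta)>0$. Now let $K$ be $\emptyset$, $\{1,2\}$, $I$, $I$, $\{2,3\}$
for $\kappa=\kappa_0,\kappa_1,\kappa_2,\kappa_3,\kappa_4$ respectively. By
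\eqref{eq:pres}, $V(\kappa)$ agrees up to depth $\gamma$ with
$U(\n)\otimes_{U(\n_K)}V_K(\kappa)$. In these depths the PBW theorem gives
\[
\gr_\ell V(\kappa)\cong S(\n/\n_K)\otimes\gr_\ell V_K(\kappa).
\]
So the root vectors outside $\n_K$ act freely. For $\kappa=\kappa_e$, the only
ones among our four roots that lie in $\Phi_K$ and satisfy $\kappa(h_\beta)>0$
are $\beta_e$ and $\beta_{e+1}$. The product of their root vectors kills $v$ by
Lemma~\ref{lem:roots}(1). This proves the claim.

Next we compare the two filtrations of $W_\gamma$. By Lagrange interpolation,
each $f_\beta^{(z_i)}$ acts on $W$ as a combination of the
$f_\beta\otimes c_\beta t^j$ with $j\le n-1\le9$. A monomial of depth $\gamma$
has at most $10$ factors, and $100(L-1)+90<100L$. Therefore
$W_\gamma^{\le L-1}\subset G_{100L-1}W_\gamma$. The reverse inclusion is clear
from \eqref{eq:span}.

Let $0\le k<100$. A vector \eqref{eq:span} in $G_{100L+k}W_\gamma$ has
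$\ell$-degree at most $L$. By Lemma~\ref{lem:roots}(2), the quotient
$G_{100L+k}W_\gamma/G_{100L-1}W_\gamma$ thus consists of the vectors
\[
\sum_{y\in X}g(y)\Bigl(\prod_ec_{\beta_e}(y_e)\Bigr)\,b(y),
\]
where $g$ is a polynomial of degree at most $k$. The numbers $c_{\beta_e}(y_e)$
are nonzero. So this quotient is isomorphic to $\C[X]_{\le k}$, compatibly for
all $k$, and the proposition follows.
\end{proof}

\subsection{Duality}
Put $D=2d+1$. Let $\mathcal{I}$ be the space of polynomials
$\phi\in\C[y_1,\ldots,y_4]$ of degree at most $D$ such that, for every $e$, the
restriction of $\phi$ to the hyperplane $y_e=y_{e+1}$ is divisible by
$p_e(y_e)$.

\begin{Lemma}\label{lem:dual}
We have $\sum_{k\ge T-D}\dim R(X)_k=\dim\mathcal{I}$. Moreover, the space of
homogeneous polynomials of degree $T-D$ that vanish in $R(X)$ determines the
space of degree $D$ parts of the elements of $\mathcal{I}$.
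\end{Lemma}

\begin{proof}
Let $A$ be the ring of functions on the grid $Z_1\times\cdots\times Z_4$,
filtered by degree. It has a basis, compatible with the filtration, of the
monomials $y^a$ with $a_e<|Z_e|$. Put $P_e(t)=\prod_{z\in Z_e}(t-z)$, and
consider the perfect pairing
\[
\langle\phi,g\rangle=\sum_y\frac{\phi(y)g(y)}{\prod_eP_e'(y_e)}
\]
on $A$, where $y$ runs over the grid. If $\deg(\phi g)\le T$, Lagrange
interpolation shows that $\langle\phi,g\rangle$ is the coefficient of
$\prod_ey_e^{|Z_e|-1}$ in $\phi g$. Counting dimensions, we get
$A_{\le T-D-1}^\perp=A_{\le D}$.

Let $I_X\subset A$ be the ideal of functions vanishing on $X$. Then $I_X^\perp$
consists of the functions vanishing off $X$. Since $D<|Z_e|$ for all $e$, the
space $A_{\le D}$ is the full space of polynomials of degree at most $D$. For
the same reason, such a polynomial vanishes on a plane $y_e=y_{e+1}=\zeta$, with
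$\zeta$ a root of $p_e$, as soon as it vanishes at the grid points of that
plane. Hence
\[
(A_{\le T-D-1}+I_X)^\perp=\mathcal{I},
\]
which gives the first statement.

It also follows that a homogeneous $g$ of degree $T-D$ vanishes in $R(X)$ if and
only if $\langle\phi,g\rangle=0$ for all $\phi\in\mathcal{I}$. Here only the
degree $D$ part of $\phi$ contributes. Every monomial of degree $D$ divides
$\prod_ey_e^{|Z_e|-1}$, so these parts are recovered by taking the orthogonal
complement again.
\end{proof}

The proof of the next lemma is given in Appendix~\ref{app:A}.

\begin{Lemma}\label{lem:I}
Let $d\in\{1,2\}$, and let $p_1,\ldots,p_4$ be pairwise coprime monic
polynomials of degree $d$. Then
\[
\dim\mathcal{I}=9(d-1)+
\bigl[\dim\operatorname{span}(p_1,p_2,p_3,p_4)=2\bigr].
\]
\end{Lemma}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $d=2$. By Propositions~\ref{prop:remove}(1) and~\ref{prop:points},
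$\ch F_z(\la)$ determines the Hilbert function of $R(X)$. By
Lemma~\ref{lem:dual} it determines $\dim\mathcal{I}$. By Lemma~\ref{lem:I}, this
dimension is $10$ if the four pairs of points are in involution, and $9$
otherwise. This proves part~2.

Let $d=1$, so that $p_e=t-z_e$. By Lemma~\ref{lem:I}, the space $\mathcal{I}$ is
a line. It contains
\[
\prod_e(y_e-z_e)-\prod_e(y_e-z_{e-1}),
\]
where $z_{e-1}$ means $z_4$ for $e=1$. Indeed, both products vanish when
$y_e=y_{e+1}=z_e$, and the quartic terms cancel. The cubic part is
\[
\sum_e(z_{e-1}-z_e)\prod_{e'\ne e}y_{e'} .
\]
By Lemma~\ref{lem:basic}(2) and Propositions~\ref{prop:remove}(2)
and~\ref{prop:points}, the isomorphism class of $F_z(\la)$ determines which
homogeneous polynomials of degree $T-3$ vanish in $R(X)$. By
Lemma~\ref{lem:dual} it determines the above cubic up to a scalar. Hence it
determines $(z_1,z_2,z_3,z_4)$ up to affine equivalence, which proves part~1.
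\qed

\section{Universality}\label{sec:univ}

Let $Z\subset\mathbb{P}^1$ be finite. Call an injection
$\iota:Z\to\mathbb{P}^1$ \emph{admissible} if it takes any four disjoint pairs
in involution to four pairs in involution. The following lemma is proved in
Appendix~\ref{app:B}.

\begin{Lemma}\label{lem:force}
Let $h$ and $a_1,\ldots,a_r$ be as in Theorem~\ref{thm:univ}. There is a finite
set $Z\subset\mathbb{P}^1$ containing $0,1,\infty,a_1,\ldots,a_r$ such that
$h(\iota(a_1),\ldots,\iota(a_r))=0$ for every admissible $\iota$ that fixes $0$,
$1$ and $\infty$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Move the set $Z$ of Lemma~\ref{lem:force} into $\C$ by a M\"obius map. List its
points so that the images of $0,1,\infty,a_1,\ldots,a_r$ come first. These are
the initial points of $z$.

For each quadruple $Q$ of disjoint pairs of $Z$ in involution, choose a
subdiagram $K_Q$ of type $A_3$ in the Dynkin diagram of $\mathfrak{sl}_N$. For
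large $N$ these subdiagrams can be taken pairwise disjoint. Prescribe the
coordinates of the weights at the nodes of $K_Q$ as follows.
\begin{itemize}
\item The eight points of $Q$ carry the first eight weights of the tuple of
Theorem~\ref{thm:main}(2) for $A_3$.
\item The remaining weights of that tuple are placed at new points, used only
for $Q$.
\item At all other points these coordinates are zero.
\end{itemize}
Coordinates at nodes outside all the $K_Q$ are zero. This defines $\la$ and $z$.

Suppose that $\ch F_{z'}(\la)=\ch F_z(\la)$. Apply Lemma~\ref{lem:basic}(3) to
$K_Q$, and then Theorem~\ref{thm:main}(2). It follows that the pairs of $z'$
corresponding to $Q$ are in involution. So $z_i\mapsto z_i'$ is admissible on
$Z$. Admissibility is unaffected by composition with M\"obius maps, and
Lemma~\ref{lem:force} gives $h(a_1(z'),\ldots,a_r(z'))=0$.
\end{proof}

\section{Discussion}\label{sec:disc}

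Conjecture~\ref{conj} holds in rank one and fails in every rank at least three.
It remains open for $A_2$, $B_2$ and $G_2$. Both of our constructions need more
room: section~\ref{sec:small} uses a trivalent node, and section~\ref{sec:three}
uses a cycle of four roots in rank three.

The dimension of each step of the fusion filtration is a lower semicontinuous
function of $z$. So $\ch F_z(\la)$ is constant on a dense Zariski open set, and
there is still a well-defined \emph{generic} $q$-analogue of each tensor product
multiplicity. An energy statistic on tensor products of arbitrary classical
crystals, extending the one on KR crystals, should be compared with this generic
character. By Theorem~\ref{thm:univ}, the complement of the open set admits no
simple description in general.

Our examples use several different highest weights. We do not know whether the
fusion powers $V(\la)^{*n}$ of a single irreducible module can depend on the
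parameters. We also do not know the least number of factors needed for a
counterexample in type $A$. The multiplicities in section~\ref{sec:three} were
chosen to shorten the proof, with no attempt to make them small.

\appendix

\section{Proof of Lemma~\ref{lem:I}}\label{app:A}

Put $\delta_e=y_e-y_{e+1}$ and $H_e=\{\delta_e=0\}$. The four forms $\delta_e$
sum to zero, and any three of them are independent. Any three of the hyperplanes
$H_e$ meet in the diagonal line $\Delta$, on which we use the coordinate
$u=y_1$. Below, $\{i,j,k,l\}=\{1,2,3,4\}$. On the plane $H_i\cap H_j$ we have
$\delta_k=-\delta_l$, and $\Delta$ is the line $\delta_k=0$.

\emph{Step 1: the constants $C_{kl}$.}
Let $\phi\in\mathcal{I}$. Its restriction to $\Delta$ is divisible by
$p_1p_2p_3p_4$, and $4d>2d+1$. So this restriction is zero. On $H_i\cap H_j$,
the polynomials $p_i(y_i)$, $p_j(y_j)$ and $\delta_k$ divide $\phi$. They are
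pairwise coprime there, as one sees by restricting to $\Delta$. Comparing
degrees, we get
\begin{equation}\label{eq:C}
\phi|_{H_i\cap H_j}=C_{kl}\,p_i(y_i)\,p_j(y_j)\,\delta_k
\end{equation}
for constants $C_{kl}=-C_{lk}$.

Modulo the square of the ideal of $\Delta$, write
$\phi\equiv\sum_e\xi_e(u)\delta_e$. Then \eqref{eq:C} gives
$\xi_k-\xi_l=C_{kl}\,p_ip_j$. Summing over the cyclic permutations of $(j,k,l)$
and dividing by $p_i$ yields
\begin{equation}\label{eq:cyc}
C_{kl}\,p_j+C_{lj}\,p_k+C_{jk}\,p_l=0 .
\end{equation}
No two of the $p_e$ are proportional. So if one constant in \eqref{eq:cyc}
vanishes, all three do. It follows that either all the $C_{kl}$ vanish or none
does. In the second case any three of the $p_e$ are dependent, so the $p_e$ span
a space of dimension two.

Let $\mathcal{I}_0\subset\mathcal{I}$ be the kernel of $\phi\mapsto C_{12}$. We
have shown that all the $C_{kl}$ vanish on $\mathcal{I}_0$, and that
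$\mathcal{I}_0=\mathcal{I}$ unless the $p_e$ span a space of dimension two.

\emph{Step 2: $\dim\mathcal{I}_0=9(d-1)$.}
For $\phi\in\mathcal{I}_0$, the restriction $\phi|_{H_i}$ is divisible by
\[
\psi_i=p_i(y_i)\,\delta_j\delta_k\delta_l ,
\]
which has degree $d+3$. If $d=1$, then $\phi$ is at most cubic, so it vanishes
on all four hyperplanes and is zero.

If $d=2$, then $\phi|_{H_i}$ is a constant multiple of $\psi_i$. Note that
$\psi_i$ vanishes on the other three hyperplanes. So $\phi$ is a combination of
the four $\psi_i$ and the five products of $\delta_1\delta_2\delta_3\delta_4$
with $1,y_1,y_2,y_3,y_4$. These nine polynomials lie in $\mathcal{I}_0$, and
restricting to the $H_i$ shows that they are independent.

\emph{Step 3: existence.}
Suppose that the $p_e$ span a space of dimension two. Since they are monic, we
can write $p_e=p+s_e\tilde p$ with distinct scalars $s_e$. The constants
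$C_{kl}=s_l-s_k$ are nonzero and satisfy \eqref{eq:cyc}. We construct
$\phi\in\mathcal{I}$ satisfying \eqref{eq:C}.

Fix $i$. By \eqref{eq:cyc} there are polynomials $\eta_e(u)$, for $e\ne i$, of
degree at most $d$, such that $\eta_k-\eta_l=C_{kl}\,p_j$ for every ordering
$(j,k,l)$ of the indices other than $i$. On $H_i\cap H_j$, the polynomial
$\sum_{e\ne i}\eta_e(u)\delta_e$ equals $C_{kl}\,p_j(u)\delta_k$. This differs
from $C_{kl}\,p_j(y_j)\delta_k$ by a multiple of $\delta_k^2$. The difference
can be removed by adding a multiple of $\delta_k\delta_l$, which does not change
the restrictions to $H_i\cap H_k$ and $H_i\cap H_l$. Doing so for each $j$, we
obtain a polynomial $g_i$ on $H_i$ of degree at most $d+1$ with
\[
g_i|_{H_i\cap H_j}=C_{kl}\,p_j(y_j)\,\delta_k\qquad\text{for all }j\ne i .
\]

The polynomials $\phi_i=p_i(y_i)g_i$ on the $H_i$ have degree at most $2d+1$ and
agree on the pairwise intersections. It remains to glue them. Suppose that
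$\phi$ has degree at most $2d+1$ and restricts to $\phi_j$ on $H_j$ for all
$j<i$. Then $\phi_i-\phi|_{H_i}$ vanishes on the distinct planes $H_i\cap H_j$
with $j<i$, so it is divisible by $\prod_{j<i}\delta_j$. Adding a multiple of
this product to $\phi$ corrects its restriction to $H_i$, and preserves the
earlier restrictions and the degree bound. After four steps we obtain an element
of $\mathcal{I}\setminus\mathcal{I}_0$. \qed

\section{Proof of Lemma~\ref{lem:force}}\label{app:B}

Say that $Z$ \emph{forces} a property if every admissible $\iota$ on $Z$ has it.
Enlarging $Z$ preserves the properties it forces. Let $A\subset\mathbb{P}^1$ be
finite with $|A|\ge4$. Call $\sigma\in PGL_2(\C)$ \emph{good for $A$} if some
finite $Z\supset A\cup\sigma A$ forces the existence of
$\sigma'\in PGL_2(\C)$ with
\[
\iota(\sigma x)=\sigma'\iota(x)\qquad\text{for all }x\in A .
\]
If $\sigma$ is good for $A$, then $\sigma^{-1}$ is good for $\sigma A$. If
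moreover $\tau$ is good for $\sigma A$, then $\tau\sigma$ is good for $A$. We
show that every $\sigma$ is good for every $A$.

First let $\tau$ be an involution with $A\cap\tau A=\emptyset$. The pairs
$\{x,\tau x\}$ with $x\in A$ are disjoint, and any four of them are in
involution. The same then holds for their images under $\iota$. An involution is
determined by two disjoint pairs that it interchanges, so a single involution
interchanges all the image pairs. Thus $\tau$ is good for $A$.

The involutions form an irreducible variety, and every element of $PGL_2(\C)$ is
a product of two of them. The conditions $A\cap\tau_1A=\emptyset$ and
$\tau_1A\cap\tau_2\tau_1A=\emptyset$ define a nonempty open set of pairs of
involutions $(\tau_1,\tau_2)$. So the elements that are good for $A$ contain a
dense open subset of $PGL_2(\C)$. Given $\sigma$, we can therefore choose $g$
such that $g$ is good for $A$ and $g\sigma^{-1}$ is good for $\sigma A$. Then
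$\sigma=(g\sigma^{-1})^{-1}g$ is good for $A$.

Now consider only admissible maps fixing $0,1,\infty$, and always take $A$ to
contain these three points. For $\sigma(t)=at$ with $a\neq0$, the map $\sigma'$
must be multiplication by $\iota(a)$. For $\sigma(t)=1-t$ we must have
$\sigma'=\sigma$. Hence any given instance of
\[
\iota(ab)=\iota(a)\iota(b),\qquad \iota(1-b)=1-\iota(b)
\]
is forced by some finite set. So is $\iota(-1)=-1$, because $\iota(-1)^2=1$ and
$\iota$ is injective. Since $a+b=a\bigl(1-(-1)(b/a)\bigr)$ for $a\ne0$, any
given instance of $\iota(a+b)=\iota(a)+\iota(b)$ is forced as well.

The value $h(a_1,\ldots,a_r)$ is computed from $0,\pm1,a_1,\ldots,a_r$ by
finitely many additions and multiplications. The union of the corresponding
finite sets forces $h(\iota(a_1),\ldots,\iota(a_r))=\iota(0)=0$. \qed

\end{document}
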